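\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=3.2cm]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=red]{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Conj}[Thm]{Conjecture}
\newtheorem{Que}[Thm]{Question}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\vol}{\operatorname{vol}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cM}{\mathcal{M}}

\title[The Kunze--Stein phenomenon for Kac--Moody groups]{The Kunze--Stein phenomenon for Kac--Moody groups and buildings of arbitrary type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that $L^p(G)*L^2(G)\subset L^2(G)$ for $1\le p<2$ whenever $G$ acts properly and Weyl-transitively on a thick locally finite building.
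In particular, complete Kac--Moody groups over finite fields are Kunze--Stein groups.
Some of them are counterexamples to Cowling's conjecture on the $L^p$-integrability of matrix coefficients.
\end{abstract}
\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Overview}

Kunze and Stein \cite{KS} discovered that convolution on $\mathrm{SL}_2(\mathbb R)$ behaves better than Young's inequality predicts.
A unimodular locally compact group $G$ is now called a \emph{Kunze--Stein group} if for every $1\le p<2$ there is a constant $C_p$ such that
\begin{equation}\label{eq-KS}
\|f*h\|_2\le C_p\|f\|_p\|h\|_2,\qquad f\in L^p(G),\ h\in L^2(G).
\end{equation}

We study this inequality for groups acting on buildings.
Let $(W,S)$ be a Coxeter system with $S$ finite, and let $\Delta$ be a locally finite building of type $(W,S)$ with Weyl distance $\delta$.
A locally compact group $G$ acting on $\Delta$ by type-preserving automorphisms acts \emph{properly} if chamber stabilizers are compact and open.
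It acts \emph{Weyl-transitively} if, for each $w\in W$, it is transitive on the pairs of chambers $(c,c')$ with $\delta(c,c')=w$.
The main examples are semisimple groups over non-archimedean local fields, for which $W$ is affine, and complete Kac--Moody groups over finite fields, for which $W$ is usually not affine.

\begin{Que}\label{que-KS}
Is every group acting properly and Weyl-transitively on a thick locally finite building a Kunze--Stein group?
\end{Que}

The inequality \eqref{eq-KS} has been established in the following situations:
\begin{enumerate}
\item Cowling \cite{Cow} proved it for connected semisimple Lie groups with finite center;
\item Nebbia \cite{Neb} proved it for closed boundary-transitive groups of automorphisms of homogeneous and semihomogeneous trees;
\item Veca \cite{Vec} proved it for simply connected semisimple groups over non-archimedean local fields;
\item Pawlak \cite{Paw} proved a version for radial functions on thick regular irreducible affine buildings, without assuming a group action;
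\item Caprace and Thom \cite{CT} obtained it for certain Weyl-transitive groups of minimal non-spherical type, for functions that are bi-invariant under a chamber stabilizer and for $p$ close to $1$.
\end{enumerate}
The groups in (1)--(3) have a cocompact amenable subgroup, which permits a reduction to analysis on the boundary.
This tool is not available for a general Kac--Moody group.

The Kunze--Stein property has several consequences in harmonic analysis.
\begin{enumerate}
\item All matrix coefficients of tempered representations lie in $L^{2+\varepsilon}(G)$ for every $\varepsilon>0$. This is a converse to \cite[Theorem~1]{CHH}.
\item It gives norm estimates for averaging operators, and hence ergodic theorems; see \cite[Section~12]{Nev}.
\item It is one of the hypotheses under which Samei and Wiersma \cite{SW} distinguish the exotic group $C^*$-algebras $C^*_{L^p}(G)$.
\end{enumerate}
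It is also the setting of the following conjecture from 1978.

\begin{Conj}[Cowling \cite{Cow}]\label{conj-cowling}
Let $G$ be a Kunze--Stein group, $\pi$ an irreducible unitary representation of $G$, and $2<p<\infty$.
If $g\mapsto\langle\pi(g)x,x\rangle$ lies in $L^p(G)$ for some $x\neq0$, then all matrix coefficients of $\pi$ lie in $L^p(G)$.
\end{Conj}

\begin{Rem}
In \cite[Conjecture~1.4]{SW} the conjecture is recorded for any representation with a cyclic vector $x$.
We have stated only the irreducible case, so a counterexample to it refutes both versions.
Samei and Wiersma proved the conclusion with $L^{p+\varepsilon}$ in place of $L^p$.
Liang \cite{Lia} recently settled Cowling's conjecture affirmatively for a class of groups containing the $S$-algebraic groups and the CCR boundary-transitive tree groups.
\end{Rem}

Our main result answers Question~\ref{que-KS} for every Coxeter type and every thickness.

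\begin{Thm}\label{thm-main}
Let $G$ act properly and Weyl-transitively on a thick locally finite building of finite rank.
Then $G$ is a Kunze--Stein group.
More precisely, there are constants $C,M$ such that \eqref{eq-KS} holds with $C_p=C(2-p)^{-M}$ for all $1\le p<2$.
\end{Thm}

The theorem applies, for example, to Kac--Moody groups of type $E_{10}$, whose buildings are neither affine nor Gromov hyperbolic.
We make no attempt to optimize $M$.
The class of groups it covers is large enough to decide Cowling's conjecture.

\begin{Thm}\label{thm-cowling}
Conjecture~\ref{conj-cowling} is false for every $2<p<\infty$.
If $q$ is a prime power with $q^{p-2}>4$, it fails for a complete Kac--Moody group of rank $3$ over $\mathbb F_q$.
\end{Thm}

\subsection{Reduction of Theorem~\ref{thm-main}}\label{subsec-reduction}

We write $\lambda$ for the left regular representation, so that $\lambda(f)h=f*h$.
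For $G$ as in Theorem~\ref{thm-main}, fix a chamber $c_0$ with stabilizer $B$ and put $\ell(g):=\ell(\delta(c_0,gc_0))$.

Our starting point is the method by which Chen and Hu \cite{CH} bounded Lusztig's $\boldsymbol a$-function.
Each term of a product $T_xT_y$ in the Hecke algebra comes from a gallery in $W$ that is folded at some of its steps.
Chen and Hu attach to the folds an equal number of pairwise intersecting walls, and they bound such families of walls by Ramsey's theorem.
They use this to control the degrees of the structure constants.
We use it to count the terms: there are only polynomially many.
This allows us to dominate convolution on $G$ by convolution on $W$, and gives the first of our two steps.

\begin{Thm}\label{thm-RD}
Let $G$ be as in Theorem~\ref{thm-main}.
There are constants $C,D$ such that $\|\lambda(f)\|\le C(1+R)^D\|f\|_2$ for every $f\in L^2(G)$ supported in $\{g\mid\ell(g)\le R\}$.
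\end{Thm}

This is an inequality of rapid decay type.
By itself it does not imply \eqref{eq-KS}; see Section~\ref{subsec-thin}.
The second and main step removes the dependence on $R$.
It works under the following hypotheses.
\begin{enumerate}
\item[(H1)] $G$ is unimodular and acts continuously, properly and cocompactly by isometries on a proper CAT(0) space $X$. A compact open subgroup $B$ of Haar measure $1$ fixes a point $o\in X$. We put $|g|:=d(o,go)$ and $G(R):=\{g\mid |g|\le R\}$.
\item[(H2)] There are $C,\kappa>0$ with $\vol(BgB)\ge C^{-1}e^{\kappa|g|}$ and $\vol G(R)\le Ce^{CR}$ for all $g$ and $R$.
\item[(H3)] There is $P(R)=C(1+R)^D$, with $C,D\ge1$, such that $\|\lambda(f)\|\le P(R)\|f\|_2$ for every $f$ supported in $G(R)$.
\end{enumerate}

\begin{Thm}\label{thm-criterion}
If \textup{(H1)--(H3)} hold, then \eqref{eq-KS} holds for all $1\le p<2$ with $C_p=C'(2-p)^{-100D}$, where $C'$ is independent of $p$.
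\end{Thm}

In the situation of Theorem~\ref{thm-main} we take for $X$ the Davis realization of $\Delta$.
Then (H1) and (H2) hold by Lemma~\ref{lem-davis} below, and (H3) is Theorem~\ref{thm-RD}.
So Theorem~\ref{thm-main} is a consequence of Theorems~\ref{thm-RD} and~\ref{thm-criterion}.

To prove Theorem~\ref{thm-criterion}, we show that a nearly extremal function on $G(R)$ has almost all of its mass on a two-sided translate of $G(R/2)$.
This follows the concentration-compactness scheme of Lions \cite{Lio}.
The places where the mass can sit are found by random sampling, an idea borrowed from Croot and Sisask \cite{CS}, with averages replaced by Sturm's inductive means \cite{Stu}.

\subsection{Outline of the paper}

Section~\ref{sec-prelim} collects what we need about buildings, folds, convolution and barycenters.
Theorem~\ref{thm-RD} is proved in Section~\ref{sec-RD}, and Theorem~\ref{thm-criterion} in Section~\ref{sec-criterion}.
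In Section~\ref{sec-examples} we specialize to Kac--Moody groups, determine how far thickness can be relaxed, and construct the representation that proves Theorem~\ref{thm-cowling}.

\section{Preliminaries}\label{sec-prelim}

The letter $C$ denotes constants that may change from line to line.
They depend only on the group, its action and the chosen base data.

\subsection{Buildings and Hecke algebras}\label{subsec-buildings}

Our reference for buildings is \cite{AB}.
Let $G$ be as in Theorem~\ref{thm-main}, with $\vol(B)=1$.
The stabilizers of the panels of $c_0$ are compact and generate $G$, so $G$ is unimodular.
All panels of type $s$ have the same cardinality $q_s+1$, and $q_s\ge2$ by thickness.
By Weyl-transitivity the double cosets of $B$ are the sets
\[G_w:=\{g\in G\mid\delta(c_0,gc_0)=w\},\qquad w\in W.\]
If $w=s_1\cdots s_k$ is reduced, then $\vol(G_w)=q_w:=q_{s_1}\cdots q_{s_k}$.

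The functions $T_w:=q_w^{-1/2}\one_{G_w}$ form an orthonormal basis of the $B$-bi-invariant functions in $L^2(G)$.
With $\xi_s:=q_s^{1/2}-q_s^{-1/2}$, they satisfy the usual relations (see \cite{Par}):
\begin{equation}\label{eq-hecke}
T_x*T_s=\begin{cases}T_{xs},&\text{if }xs>x,\\ T_{xs}+\xi_sT_x,&\text{if }xs<x.\end{cases}
\end{equation}

\begin{Lem}\label{lem-davis}
The action of $G$ on the Davis realization $X$ of $\Delta$ satisfies \textup{(H1)} and \textup{(H2)}.
Moreover, $|g|\le C\ell(g)$ and $\ell(g)\le C(1+|g|)$.
\end{Lem}

\begin{proof}
The space $X$ is complete and CAT(0) by \cite{Dav}.
It is glued from copies of one finite complex, one for each chamber, and its point stabilizers are the stabilizers of spherical residues.
These residues are finite, so $X$ is proper and the action is proper and cocompact.
Take $o$ in the interior of $c_0$.
The comparison of $|g|$ with $\ell(g)$ is the \v Svarc--Milnor lemma.
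Finally, $\vol(BgB)\ge2^{\ell(g)}$, and the number of chambers within gallery distance $n$ of $c_0$ is at most exponential in $n$.
\end{proof}

\subsection{Folds and intersecting sets}

Fix a reduced expression for each element of $W$.
For $y=s_1\cdots s_k$ and $I\subset\{1,\dots,k\}$, let $y_I$ be the product of the letters $s_j$ with $j\notin I$, in their original order.

\begin{Def}
The set $I$ is a \emph{fold set} for $(x,y)$ if, for each $i\in I$, the element $u:=x\prod_{j<i,\,j\notin I}s_j$ satisfies $us_i<u$.
\end{Def}

Applying \eqref{eq-hecke} to one letter of $y$ at a time gives
\begin{equation}\label{eq-expansion}
T_x*T_y=\sum_{I\text{ a fold set}}\Big(\prod_{i\in I}\xi_{s_i}\Big)T_{xy_I}=:\sum_{z\in W}f_{x,y,z}T_z.
\end{equation}
A set of reflecting hyperplanes of $W$ is \emph{intersecting} if any two of them meet in the interior of the Tits cone.

\begin{Thm}[Chen--Hu {\cite[Theorems~1.4 and~1.5]{CH}}]\label{thm-CH}
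For every fold set $I$ there is an intersecting set of cardinality $|I|$.
The cardinalities of intersecting sets are bounded by a constant $N$ depending only on $(W,S)$.
\end{Thm}

We need the following counting consequence.

\begin{Cor}\label{cor-count}
Let $x,y,z\in W$.
\begin{enumerate}
\item We have $0\le f_{x,y,z}\le C(1+\ell(y))^N$.
\item If $f_{x,y,z}\ne0$, then $x^{-1}z=y_I$ for some $I$ with $|I|\le N$.
\item For fixed $x$ and $z$, at most $(1+\ell(z))^N$ elements $y$ satisfy $f_{x,y,z}\neq0$.
\end{enumerate}
\end{Cor}

\begin{proof}
A set of $k$ elements has at most $(1+k)^N$ subsets of size at most $N$.
So (1) and (2) follow from \eqref{eq-expansion} and Theorem~\ref{thm-CH}.
For (3), note that
\[f_{x,y,z}=\langle T_x*T_y,T_z\rangle=\langle T_y,T_{x^{-1}}*T_z\rangle=f_{x^{-1},z,y},\]
and that the expansion of $T_{x^{-1}}*T_z$ has at most $(1+\ell(z))^N$ terms.
\end{proof}

\subsection{Convolution operators}\label{subsec-conv}

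Let $G$ be unimodular and put $f^*(g):=\overline{f(g^{-1})}$.
We use the following facts without further comment.
We have $\lambda(f)^*=\lambda(f^*)$ and $\|\lambda(f)\|\le\|f\|_1$.
If $|f|\le f'$, then $\|\lambda(f)\|\le\|\lambda(f')\|$.
If $f\ge0$, then $\|\lambda(f)\|$ can be computed on nonnegative unit vectors.
Left and right translations of $f$ change neither $\|f\|_p$ nor $\|\lambda(f)\|$.

For the discrete group $W$ we need Fendler's Haagerup inequality, summed over spheres.

\begin{Thm}[Fendler \cite{Fen}]\label{thm-fendler}
There are constants $C,D_0$ such that
\[\|a*b\|_2\le C(1+R)^{D_0}\|a\|_2\|b\|_2\]
for all $a,b\in\ell^2(W)$ supported on elements of length at most $R$.
\end{Thm}

\subsection{Barycenters}

Let $X$ be a proper CAT(0) space; see \cite{BH} for background.
If $z_t$ is the point at fraction $t$ along the geodesic $[z_0,z_1]$, then
\begin{equation}\label{eq-CAT0}
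d(z_t,y)^2\le(1-t)d(z_0,y)^2+t\,d(z_1,y)^2-t(1-t)d(z_0,z_1)^2.
\end{equation}
Let $\mu$ be a finitely supported probability measure on $X$.
The function $x\mapsto\int d(x,y)^2\,d\mu(y)$ has a unique minimizer $b$, the \emph{barycenter} of $\mu$, and its minimum $V$ is the \emph{variance} of $\mu$.
Integrating \eqref{eq-CAT0} with $z_0=b$ and letting $t\to0$ gives
\begin{equation}\label{eq-variance}
\int d(x,y)^2\,d\mu(y)\ge d(x,b)^2+V,\qquad x\in X.
\end{equation}

The \emph{inductive means} of points $z_1,z_2,\dots$ are defined as follows.
Put $S_1:=z_1$, and let $S_{k+1}$ be the point at fraction $1/(k+1)$ along $[S_k,z_{k+1}]$.
Since balls are convex, a ball containing the $z_j$ contains the $S_k$.

\begin{Lem}[Sturm \cite{Stu}]\label{lem-sturm}
If $z_1,z_2,\dots$ are independent with law $\mu$, then $\EE\,d(S_k,b)^2\le V/k$.
\end{Lem}

\begin{proof}
The case $k=1$ is clear.
With $t=1/(k+1)$, inequalities \eqref{eq-CAT0} and \eqref{eq-variance} give
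$\EE\,d(S_{k+1},b)^2\le(1-t)^2\,\EE\,d(S_k,b)^2+t^2V$.
By induction this is at most $V/(k+1)$.
\end{proof}

The next lemma says that a single Lipschitz function detects the spread of a measure.
Looking at directions from the barycenter for this purpose is an idea of Izeki and Nayatani \cite{IN}.

\begin{Lem}\label{lem-lipschitz}
Suppose that the isometry group of $X$ is cocompact.
There is a constant $C$ such that every finitely supported probability measure $\mu$, with barycenter $b$, admits a $1$-Lipschitz function $\varphi:X\to\mathbb R$ with
\[\int d(b,y)\,d\mu(y)\le1+C\iint|\varphi(y)-\varphi(y')|\,d\mu(y)\,d\mu(y').\]
\end{Lem}

\begin{proof}
By properness and cocompactness there is $n_0$ such that every sphere of radius $1$ can be partitioned into at most $n_0$ sets of diameter at most $1$.
Classify the points $y\in\operatorname{supp}\mu$ with $d(b,y)\ge1$ according to the part in which $[b,y]$ meets the unit sphere about $b$.
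If there are no such points, there is nothing to prove.
Otherwise some nonempty class $Y$ satisfies
\[\int d(b,y)\,d\mu\le1+n_0\int_Yd(b,y)\,d\mu.\]
By comparison, $\angle_b(y,y')\le\pi/3$ for $y,y'\in Y$.

Fix $z\in Y$ and put $\varphi(y):=d(b,y)\cos\angle_b(y,z)$, with $\varphi(b)=0$.
Send $y$ to the point of the Euclidean plane with polar coordinates $(d(b,y),\angle_b(y,z))$.
This map is $1$-Lipschitz, by the triangle inequality for angles and the CAT(0) law of cosines.
Its first Cartesian coordinate is $\varphi$, so $\varphi$ is $1$-Lipschitz.

By the first variation formula \cite[II.3.6]{BH}, the derivative of $\int d(\cdot,y)^2d\mu(y)$ at $b$ along $[b,z]$ equals $-2\int\varphi\,d\mu$.
As $b$ is a minimizer, $\int\varphi\,d\mu\le0$.
Hence
\[\iint|\varphi(y)-\varphi(y')|\,d\mu\,d\mu\ge\int_Y\Big(\varphi(y)-\int\varphi\,d\mu\Big)d\mu(y)\ge\frac12\int_Yd(b,y)\,d\mu(y),\]
and $C=2n_0$ works.
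\end{proof}

\section{Proof of Theorem~\ref{thm-RD}}\label{sec-RD}

We first treat bi-invariant functions.
For right-angled $W$, a Haagerup inequality for the Hecke algebra was obtained by Caspers, Klisse and Larsen \cite{CKL}.

\begin{Lem}\label{lem-hecke-RD}
There is $P(R)=C(1+R)^D$, with $C\ge1$, such that
\[\Big\|\Big(\sum_x a(x)T_x\Big)*\Big(\sum_y b(y)T_y\Big)\Big\|_2\le P(R)\|a\|_2\|b\|_2\]
for all nonnegative functions $a,b$ on $W$ supported on elements of length at most $R$.
\end{Lem}

\begin{proof}
Define $\tilde b\ge0$ on $W$ by
\[\tilde b(u)^2:=\sum_{(y,I):\ |I|\le N,\ y_I=u}b(y)^2.\]
Then $\tilde b$ is supported in length at most $R$, and $\|\tilde b\|_2^2\le(1+R)^N\|b\|_2^2$.
The coefficient of $T_z$ in the product is $\sum_xa(x)\sum_yb(y)f_{x,y,z}$, which vanishes unless $\ell(z)\le2R$.

Fix $x$ and such a $z$.
By Corollary~\ref{cor-count}(3), the inner sum has at most $(1+2R)^N$ nonzero terms.
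In each of them $b(y)\le\tilde b(x^{-1}z)$ and $f_{x,y,z}\le C(1+R)^N$, by parts (2) and (1) of that corollary.
So the coefficient of $T_z$ is at most $C(1+R)^{2N}(a*\tilde b)(z)$, where the convolution is taken in $W$.
Now apply Theorem~\ref{thm-fendler}.
\end{proof}

The remaining two steps use familiar devices; compare \cite{Laf} and \cite{CPS}.

\begin{Lem}\label{lem-two-balls}
If $f,h\ge0$ are supported in $\{\ell\le R\}$, then $\|f*h\|_2\le P(R)\|f\|_2\|h\|_2$.
\end{Lem}

\begin{proof}
Put $f^\sharp(g):=\big(\iint_{B\times B}f(b_1gb_2^{-1})^2\,db_1db_2\big)^{1/2}$.
This function is bi-invariant, is supported in $\{\ell\le R\}$, and has the same $L^2$-norm as $f$.
For $u\ge0$ in $L^2(G)$, invariance of the Haar measure gives
\[\langle f*h,u\rangle=\iint_{G^2}\int_{B^3}f(b_1gb_2^{-1})\,h(b_2tb_3^{-1})\,u(b_1gtb_3^{-1})\,db_1db_2db_3\,dg\,dt.\]
Two applications of the Cauchy--Schwarz inequality bound the integral over $B^3$ by $f^\sharp(g)h^\sharp(t)u^\sharp(gt)$.
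Thus $\langle f*h,u\rangle\le\|f^\sharp*h^\sharp\|_2\|u\|_2$, and Lemma~\ref{lem-hecke-RD} applies.
\end{proof}

We now prove Theorem~\ref{thm-RD}.
We may assume $f\ge0$.
Put $h_0:=f^**f$ and $h_{j+1}:=h_j*h_j$, so that $h_j$ is supported in $\{\ell\le2^{j+1}R\}$.
Lemma~\ref{lem-two-balls} and the inequality $P(2^iR)\le2^{iD}P(R)$ yield
\[\|h_j\|_2^{2^{-j}}\le\|h_0\|_2\prod_{i\ge1}P(2^iR)^{2^{-i}}\le4^DP(R)^2\|f\|_2^2.\]
Let $\psi\in L^1(G)\cap L^2(G)$ with $\|\psi\|_2=1$.
Since $\lambda(h_0)$ is self-adjoint,
\[\|\lambda(h_0)\psi\|_2\le\|h_j*\psi\|_2^{2^{-j}}\le\big(\|h_j\|_2\|\psi\|_1\big)^{2^{-j}}.\]
Letting $j\to\infty$ gives $\|\lambda(f)\|^2=\|\lambda(h_0)\|\le4^DP(R)^2\|f\|_2^2$.
This proves Theorem~\ref{thm-RD}.

\section{Proof of Theorem~\ref{thm-criterion}}\label{sec-criterion}

In this section we assume only (H1)--(H3).
For $3/2\le p<2$ put
\[\Lambda_p(R):=\sup\{\|\lambda(f)\|\mid f\ge0,\ \|f\|_p\le1,\ f\text{ is supported in }G(R)\}.\]
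If $\|f\|_p\le1$, then $\|f\one_{f>1}\|_1\le1$ and $\|f\one_{f\le1}\|_2\le1$.
Together with the choice $f=\one_B$, this shows that
\begin{equation}\label{eq-apriori}
1\le\Lambda_p(R)\le1+P(R).
\end{equation}
We shall compare consecutive dyadic scales.

\begin{Thm}\label{thm-halving}
There are $R_0$ and $C$, independent of $p$, such that
\[\Lambda_p(R)\le(1+CR^{-1/36})\,\Lambda_p(R/2)\qquad\text{whenever }R\ge R_1:=\max\{R_0,(2-p)^{-100}\}.\]
\end{Thm}

This implies Theorem~\ref{thm-criterion}.
Indeed, the product $\prod_{j\ge1}(1+C2^{-j/36})$ converges, so
\[\sup_R\Lambda_p(R)\le C\Lambda_p(R_1)\le C(2-p)^{-100D}\]
by \eqref{eq-apriori}.
Monotone convergence gives \eqref{eq-KS} for $3/2\le p<2$.
If $1\le p<3/2$, $f\ge0$ and $\|f\|_p\le1$, then $\|f\one_{f>1}\|_1\le1$ and $\|f\one_{f\le1}\|_{3/2}\le1$, which settles the remaining range.

For the rest of the section we fix $p$ and $R\ge R_1$.
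We will enlarge $R_0$ finitely many times, never in a way that depends on $p$.
Put
\[\Lambda:=\Lambda_p(R),\qquad K:=\exp(R^{1/50}),\qquad r:=8R^{2/3},\]
and assume $K\ge\max\{2,R^2,P(2R)\}$.
For $x,y\in X$ let
\[G(x,y):=\{g\in G\mid d(gx,y)\le r\}.\]
By cocompactness there is $\rho$ such that every $x\in X$ admits $\gamma_x\in G$ with $d(\gamma_xo,x)\le\rho$.
Then
\begin{equation}\label{eq-translate}
\{g\in G\mid d(gx,y)\le t\}\subset\gamma_y\,G(t+2\rho)\,\gamma_x^{-1},\qquad t\ge0.
\end{equation}

\subsection{The construction of the pieces \texorpdfstring{$f_i$}{fi}}

Choose $f\ge0$ supported in $G(R)$ with $\|f\|_p\le1$ and $\|\lambda(f)\|\ge\Lambda-1/R$.
We cut $f$ into pieces by means of the next proposition, whose proof is given in Section~\ref{subsec-sampling}.

\begin{Prop}\label{prop-sampling}
Let $E\subset G(R)$ be measurable, with $\vol(E)\le K^2$ and $\|\lambda(\one_E)\|\ge K^{-2}$.
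Then there are $x,y\in X$ within distance $2R$ of $o$ such that
\[\vol(E\cap G(x,y))\ge\exp(-R^{0.69}).\]
\end{Prop}

The very large and very small values of $f$ are negligible.
Indeed, $\|f\one_{f>K}\|_1\le K^{1-p}\le1/R$.
Also $\|f\one_{f<1/K}\|_2^2\le K^{p-2}\le\exp(-R^{1/100})$, so $\|\lambda(f\one_{f<1/K})\|\le1/R$ by (H3).

The remaining set $E_0:=\{1/K\le f\le K\}$ has measure at most $K^p\le K^2$.
As long as $\|\lambda(\one_{E_{i-1}})\|\ge K^{-2}$, apply Proposition~\ref{prop-sampling} to $E_{i-1}$ to obtain points $x_i,y_i$, and put
\[f_i:=f\one_{E_{i-1}\cap G(x_i,y_i)},\qquad E_i:=E_{i-1}\setminus G(x_i,y_i).\]
The process stops after $n\le K^2\exp(R^{0.69})$ steps, and then $\|\lambda(f\one_{E_n})\|\le1/K\le1/R$.

For $J\subset\{1,\dots,n\}$ write $f_J:=\sum_{i\in J}f_i$ and $m(J):=\|f_J\|_p^p$, and let $f':=f_1+\dots+f_n$.
Since $\Lambda\ge1$, the construction has the following properties.
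\begin{enumerate}
\item[$\mathbf N$:] $n\le\exp(R^{0.7})$.
\item[$\mathbf S$:] $0\le f_i\le K\one_{G(x_i,y_i)}$, and $x_i,y_i$ lie within distance $2R$ of $o$.
\item[$\mathbf M$:] $m$ is a measure on $\{1,\dots,n\}$ of total mass at most $1$, and $\|\lambda(f_J)\|\le\Lambda\,m(J)^{1/p}$.
\item[$\mathbf E$:] $\|\lambda(f')\|\ge(1-4/R)\Lambda$.
\end{enumerate}
The letters refer to number, support, mass and extremality.
The functions $f_i^*$ have the same four properties, with the same $m$ and with $x_i$ and $y_i$ exchanged.

\subsection{Some preparations}

Pieces with distant targets are almost orthogonal.
This is the only place where (H2) is used.

\begin{Lem}\label{lem-orthogonal}
The sum of $\|\lambda(f_j)^*\lambda(f_i)\|$ over all pairs $(i,j)$ with $d(y_i,y_j)>R^{3/4}$ is at most $R^{-2}$.
\end{Lem}

\begin{proof}
Let $\Pi:=\lambda(\one_B)$, an orthogonal projection.
For $t\in G$ we have $\Pi\lambda(t)\Pi=\vol(BtB)^{-1}\lambda(\one_{BtB})$.
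So (H3) and (H2) give
\[\|\Pi\lambda(t)\Pi\|\le P(|t|)\vol(BtB)^{-1/2}\le Ce^{-\kappa|t|/3}.\]
The function $\chi:=\one_{G(r+2\rho)}$ is symmetric and bi-invariant, so $\lambda(\chi)$ is self-adjoint and $\lambda(\chi)=\Pi\lambda(\chi)\Pi$.
By $\mathbf S$ and \eqref{eq-translate}, $f_i$ is dominated by $K$ times a translate of $\chi$, and the operator of this translate is $\lambda(\gamma_{y_i})\lambda(\chi)\lambda(\gamma_{x_i}^{-1})$.
Put $t:=\gamma_{y_j}^{-1}\gamma_{y_i}$, so that $|t|\ge d(y_i,y_j)-2\rho$.
For the pairs in question we obtain
\[\|\lambda(f_j)^*\lambda(f_i)\|\le K^2\|\chi\|_1^2\,\|\Pi\lambda(t)\Pi\|\le\exp\big(CR^{2/3}-\kappa R^{3/4}/3\big).\]
By $\mathbf N$ there are at most $\exp(2R^{0.7})$ pairs, and the lemma follows for large $R_0$.
\end{proof}

Because $p<2$, an almost extremal function cannot split into almost orthogonal parts.
The next lemma makes this precise.

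\begin{Lem}\label{lem-interval}
For every $1$-Lipschitz function $\varphi:X\to\mathbb R$ there is an interval $U$ of length $R^{7/8}$ such that $m(\{i\mid\varphi(y_i)\in U\})\ge1-R^{-1/9}$.
\end{Lem}

\begin{proof}
Let $L:=R^{7/8}$, and let $m_*$ be the maximum of $m(\{i\mid\varphi(y_i)\in U\})$ over intervals $U$ of length $L$.
Choose $\tau\in[0,L)$ uniformly at random.
Partition $\{1,\dots,n\}$ into blocks $J$ according to which interval $[\tau+kL,\tau+(k+1)L)$, $k\in\mathbb Z$, contains $\varphi(y_i)$.
If $d(y_i,y_j)\le R^{3/4}$, then $i$ and $j$ lie in the same block with probability at least $1-R^{-1/8}$.

Let $\psi\ge0$ be a unit vector in $L^2(G)$.
All the numbers $\langle\lambda(f_i)\psi,\lambda(f_j)\psi\rangle$ are nonnegative.
So Lemma~\ref{lem-orthogonal} and $\mathbf M$ give
\begin{align*}
(1-R^{-1/8})\big(\|\lambda(f')\psi\|_2^2-R^{-2}\big)&\le\EE\sum_J\|\lambda(f_J)\psi\|_2^2\\
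&\le\Lambda^2\,\EE\sum_Jm(J)^{2/p}\le\Lambda^2m_*^{2/p-1}.
\end{align*}
Take the supremum over $\psi$.
By $\mathbf E$ and $\Lambda\ge1$ we get $m_*^{2/p-1}\ge1-2R^{-1/8}$.
Since $p/(2-p)\le2R^{1/100}$, Bernoulli's inequality yields
\[m_*\ge1-4R^{1/100-1/8}\ge1-R^{-1/9}.\qedhere\]
\end{proof}

\begin{Cor}\label{cor-ball}
There are $x_*,y_*\in X$ such that
\[J_*:=\{i\mid d(x_i,x_*)\le R^{17/18}\text{ and }d(y_i,y_*)\le R^{17/18}\}\]
has a complement $J_*^c$ with $m(J_*^c)\le CR^{-1/18}$.
\end{Cor}

\begin{proof}
Let $\mu$ be the image of $m$ under $i\mapsto y_i$, normalized to have mass $1$, and let $y_*$ be its barycenter.
The support of $\mu$ has diameter at most $4R$.
By Lemma~\ref{lem-interval}, every $1$-Lipschitz function $\varphi$ satisfies
\[\iint|\varphi(y)-\varphi(y')|\,d\mu\,d\mu\le R^{7/8}+2R^{-1/9}\cdot4R\le9R^{8/9}.\]
Lemma~\ref{lem-lipschitz} then gives $\int d(y_*,y)\,d\mu\le CR^{8/9}$.
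By Markov's inequality, the indices with $d(y_i,y_*)>R^{17/18}$ have mass at most $CR^{-1/18}$.
The same argument applied to the $f_i^*$ produces $x_*$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-halving}}

If $i\in J_*$ and $g\in G(x_i,y_i)$, then $d(gx_*,y_*)\le r+2R^{17/18}$.
By \eqref{eq-translate}, the function $f_{J_*}$ is supported in $\gamma_{y_*}G(R/2)\gamma_{x_*}^{-1}$ once $R_0$ is large.
Hence $\|\lambda(f_{J_*})\|\le\Lambda_p(R/2)$.
By $\mathbf M$ and Corollary~\ref{cor-ball}, the other pieces satisfy $\|\lambda(f_{J_*^c})\|\le CR^{-1/36}\Lambda$.
Now $\mathbf E$ gives
\[(1-4/R)\Lambda\le\Lambda_p(R/2)+CR^{-1/36}\Lambda.\]
Since $\Lambda$ is finite, Theorem~\ref{thm-halving} follows.
It remains to prove Proposition~\ref{prop-sampling}.

\subsection{Proof of Proposition~\ref{prop-sampling}}\label{subsec-sampling}

We first find a matrix coefficient that is large on a substantial part of $E$ and comes from vectors supported near the identity.
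Put $u:=\one_E$ and $h:=u^**u$.
Then $h\ge0$ is supported in $G(2R)$, and by (H3)
\[K^{-4}\le\|\lambda(u)\|^2=\|\lambda(h)\|\le K\|h\|_2.\]
Let $\zeta:=h/\|h\|_2$ and $\eta:=u/\|u\|_2$, and define
\[c(g):=\langle\lambda(g)\zeta,\eta\rangle=\int_G\zeta(t)\eta(gt)\,dt\in[0,1].\]
Since $\langle u*h,u\rangle=\|h\|_2^2$ and $\|u\|_2\le K$, we have
\[\int_Ec(g)\,dg=\frac{\|h\|_2}{\|u\|_2}\ge K^{-6}.\]
As $\vol(E)\le K^2$, the set $E':=\{g\in E\mid c(g)\ge K^{-9}\}$ has measure at least $K^{-6}-K^{-7}\ge K^{-7}$.

Let $\mu$ and $\nu$ be the images of the probability measures $\zeta(t)^2dt$ and $\eta(t)^2dt$ under $t\mapsto to$.
They are supported in the ball of radius $2R$ about $o$.
Their supports are finite, because $G(2R)$ is a finite union of cosets $tB$.

\begin{Lem}\label{lem-coupling}
For each $g\in E'$ there is a probability measure $\mu_g$ on $X$ with $\mu_g\le K^{19}\mu$ and $g_*\mu_g\le K^{19}\nu$.
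\end{Lem}

\begin{proof}
Let $\omega(t):=\min\{\zeta(t)^2,\eta(gt)^2\}$.
The corresponding maximum has integral at most $2$.
By the Cauchy--Schwarz inequality $c(g)^2\le2\int\omega$, so $\int\omega\ge K^{-19}$.
Take for $\mu_g$ the image of $\omega(t)\,dt/\int\omega$ under $t\mapsto to$.
\end{proof}

Let $k:=\lceil R^{2/3}\rceil$.
Let $x$ be the inductive mean of $k$ independent samples from $\mu$, and let $y$ be the inductive mean of $k$ further independent samples from $\nu$.
The random pair $(x,y)$ takes finitely many values, and both points lie within distance $2R$ of $o$.
Its law does not depend on $g$.

Fix $g\in E'$ and let $b$ be the barycenter of $\mu_g$.
The variance of $\mu_g$ is at most $4R^2$.
By Lemma~\ref{lem-sturm} and Markov's inequality, the inductive mean of $k$ samples from $\mu_g$ lies within $4R^{2/3}=r/2$ of $b$ with probability at least $3/4$.
Since $\mu^{\otimes k}\ge K^{-19k}\mu_g^{\otimes k}$, we obtain
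\[\mathbb P\big(d(x,b)\le r/2\big)\ge\tfrac34K^{-19k}.\]
The measure $g_*\mu_g$ has barycenter $gb$ and the same variance, so likewise
\[\mathbb P\big(d(y,gb)\le r/2\big)\ge\tfrac34K^{-19k}.\]
These two events are independent, and together they imply $g\in G(x,y)$.
Integrating over $g\in E'$ gives
\[\EE\,\vol(E'\cap G(x,y))\ge\tfrac12K^{-38k-7}\ge\exp(-R^{0.69})\]
for large $R_0$, because $2/3+1/50<0.69$.
Some value of $(x,y)$ attains at least the expectation.
This proves Proposition~\ref{prop-sampling}, and with it Theorems~\ref{thm-criterion} and~\ref{thm-main}.

\section{Special cases and examples}\label{sec-examples}

\subsection{Kac--Moody groups}

A complete Kac--Moody group over $\mathbb F_q$ acts properly and strongly transitively, hence Weyl-transitively, on a building with all $q_s=q$; see \cite[Chapter~8]{Mar}.
So Theorem~\ref{thm-main} applies for every generalized Cartan matrix and every $q$.
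We record two consequences.

\begin{Cor}
Let $G$ be a complete Kac--Moody group over a finite field, or any other group as in Theorem~\ref{thm-main}.
\begin{enumerate}
\item A unitary representation of $G$ is tempered if and only if all its matrix coefficients lie in $L^{2+\varepsilon}(G)$ for every $\varepsilon>0$.
\item Every $E\subset G$ of finite measure satisfies $\|\lambda(\one_E)\|\le C\vol(E)^{1/2}\big(\log(e^2+\vol(E))\big)^M$.
\end{enumerate}
\end{Cor}

\begin{proof}
If $\pi$ is tempered, then $\|\pi(f)\|\le\|\lambda(f)\|\le C_p\|f\|_p$ for $f\in L^1\cap L^p$ and $1<p<2$.
By duality the coefficients of $\pi$ lie in $L^{p/(p-1)}(G)$.
The converse is \cite[Theorem~1]{CHH}.
For (2), take $1/p=1/2+1/\log(e^2+\vol(E))$ in Theorem~\ref{thm-main}.
\end{proof}

\subsection{Buildings that are not thick}\label{subsec-thin}

Allow $q_s=1$, and put $J:=\{s\in S\mid q_s=1\}$.
Then $G$ is a Kunze--Stein group if and only if the parabolic subgroup $W_J$ is finite.

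Indeed, thickness was used only for the lower bound on $\vol(BgB)$ in (H2).
If $W_J$ is finite with longest element $w_J$, then any $\ell(w_J)+1$ consecutive letters of a reduced word include a letter outside $J$.
So $q_w$ still grows exponentially with $\ell(w)$, and the proof goes through.

If $W_J$ is infinite, choose $w\in W_J$ of infinite order.
By \eqref{eq-hecke} we have $T_{w^i}*T_{w^j}=T_{w^{i+j}}$.
The function $f:=T_w+\dots+T_{w^n}$ has $\|f\|_p=n^{1/p}$ and $\|f*f\|_2^2\ge n^3/2$.
So \eqref{eq-KS} fails for every $p>1$, although the inequality of Theorem~\ref{thm-RD} still holds.

\subsection{A counterexample to Conjecture~\ref{conj-cowling}}

We now prove Theorem~\ref{thm-cowling}.
From here on $2<p<\infty$ and $q^{p-2}>4$.
Let $G$ be a complete Kac--Moody group over $\mathbb F_q$ whose Cartan matrix is $3\times3$ with all off-diagonal entries $-2$.
It is a Kunze--Stein group by Theorem~\ref{thm-main}.
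Its Weyl group $W=\langle s_1,s_2,s_3\rangle$ is a free product of three groups of order $2$.
Reduced words in $W$ are unique, and the incidence graph of chambers and panels of $\Delta$ is a tree.

By a \emph{triple} we mean three orthogonal projections $Q_1,Q_2,Q_3$ on a Hilbert space $\cM$.
It is \emph{irreducible} if only scalars commute with all the $Q_i$.
Put $A_i:=Q_i-q^{-1}(1-Q_i)$, and $A_w:=A_{i_1}\cdots A_{i_n}$ for $w=s_{i_1}\cdots s_{i_n}$ reduced.

\subsubsection{From triples to representations}

The gluing argument below is the usual one for free products of positive definite functions; compare \cite{Boz}.

\begin{Lem}\label{lem-dilation}
For every irreducible triple there is an irreducible unitary representation $\pi$ of $G$, on a space containing $\cM$, such that $\langle\pi(g)x,y\rangle=\langle A_wx,y\rangle$ for $g\in G_w$ and $x,y\in\cM$.
\end{Lem}

\begin{proof}
We claim that the operator-valued kernel $k(c,c'):=A_{\delta(c,c')}$ on chambers is positive definite.
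On a panel of type $s_i$, its matrix is unitarily equivalent to the direct sum of $1+qA_i\ge0$ and $q$ copies of $1-A_i\ge0$.

Suppose that $k$ is positive definite on a connected union $Y$ of panels, and let $Y'$ be a panel meeting $Y$ in a single chamber $c$.
Then $k(a,a')=k(a,c)k(c,a')$ for $a\in Y$ and $a'\in Y'$.
On each of $Y$ and $Y'$, write $k(a,a')=V_a^*V_{a'}$ with isometries $V_a$ from $\cM$ into a Hilbert space.
Glue the two spaces along $V_c\cM$, keeping the orthogonal complements of $V_c\cM$ orthogonal to each other.
This realizes $k$ on $Y\cup Y'$, and the claim follows by induction.

So there are isometries $V_c:\cM\to\mathcal H$, whose ranges span a dense subspace, with $V_c^*V_{c'}=k(c,c')$.
The formula $\pi(g)V_c:=V_{gc}$ defines a unitary representation, which is continuous because chamber stabilizers are open.
Identifying $\cM$ with $V_{c_0}\cM$, we get the stated coefficients.

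For a chamber $c$, let $Z:=\sum_{\delta(c,c')=s_i}V_{c'}-qV_cA_i$.
Then
\[Z^*Z=q+q(q-1)A_i-q^2A_i^2=q(1-A_i)(1+qA_i)=0.\]
By induction on $\ell(w)$ it follows that $\sum_{\delta(c_0,c)=w}V_c=q^{\ell(w)}V_{c_0}A_w$.
Since $B$ is transitive on these chambers $c$, the projection onto the $B$-fixed vectors maps every $V_c\cM$ into $\cM$.
Thus $\cM$ is exactly the space of $B$-fixed vectors.
An operator commuting with $\pi$ therefore preserves $\cM$, and there it commutes with the $A_i$.
So it is scalar on $\cM$, and hence on $\mathcal H$.
\end{proof}

The $p$-th power of the $L^p$-norm of the coefficient in Lemma~\ref{lem-dilation} is
\[F(x,y):=\sum_{w\in W}q^{\ell(w)}|\langle A_wx,y\rangle|^p.\]
If all coefficients of $\pi$ lie in $L^p(G)$, then $F$ is bounded on pairs of unit vectors, by the closed graph theorem and the uniform boundedness principle.
So it suffices to find an irreducible triple for which $F(x,x)<\infty$ for some $x\ne0$, while $F$ is unbounded on pairs of unit vectors.

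\subsubsection{The blocks}

Call a finite-dimensional triple \emph{summable} if $\sum_n\sigma_n<\infty$, where
\[\sigma_n:=\sum_{\ell(w)=n}q^n\|A_w\|^p.\]
Since $\sigma_{n+n'}\le\sigma_n\sigma_{n'}$, this holds if and only if $\sigma_n<1$ for some $n\ge1$.
Hence the summable triples on a fixed space form an open set, on which the series converges locally uniformly.
In particular, $F(x,y)$ is continuous on this set.
A direct sum of two summable triples is summable.

For $0\le t\le1$, let $u^1(t),u^2(t),u^3(t)\in\mathbb R^3$ be unit vectors with pairwise inner products $t$, depending continuously on $t$.
Let $\mathbf Q(t)$ be the triple of projections of $\mathbb C^3$ onto these three lines.
For $t=0$ we have $\|A_iA_j\|=1/q$ when $i\neq j$.
So for even $n\ge2$,
\[\sigma_n\le\tfrac32\big(2q^{1-p/2}\big)^n,\]
and $\mathbf Q(0)$ is summable.
For $t=1$ we have $\|A_w\|=1$ for all $w$, and $\mathbf Q(1)$ is not summable.

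Let $t_*\in(0,1]$ be the least $t$ for which $\mathbf Q(t)$ is not summable.
By Fatou's lemma, $\sum_n\sigma_n\to\infty$ as $t\uparrow t_*$.
We can therefore choose $0<t_1<t_2<\dots<t_*$, unit vectors $x_n,y_n\in\mathbb C^3$, and finite sets $W_n\subset W$ such that $\mathbf Q(t_n)$ satisfies
\begin{equation}\label{eq-large}
\sum_{w\in W_n}q^{\ell(w)}|\langle A_wx_n,y_n\rangle|^p>n.
\end{equation}

\subsubsection{Coupling the blocks}

Let $\cM:=\bigoplus_{n\ge1}\mathbb C^3$.
We regard $x_n$, $y_n$ and $u_n^i:=u^i(t_n)$ as vectors in the $n$-th summand.
The unit vector $b_n:=(u_n^1-u_n^2)/\|u_n^1-u_n^2\|$ is orthogonal to $u_n^3$ but not to $u_n^1$.
Given angles $\varepsilon_n\in[0,\pi/2)$, put
\[v_n:=(\cos\varepsilon_n)\,u_n^3+(\sin\varepsilon_n)\,b_{n+1}.\]
These vectors are orthonormal.
Let $Q_1$, $Q_2$ and $Q_3$ be the projections onto the closed spans of the $u_n^1$, the $u_n^2$ and the $v_n$, respectively.

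\begin{Lem}\label{lem-irreducible}
If all $\varepsilon_n$ are positive, this triple is irreducible.
\end{Lem}

\begin{proof}
Let $T$ be self-adjoint and commute with the $Q_i$.
The numbers $t_n^2$ are simple eigenvalues of $Q_1Q_2Q_1$, with eigenvectors $u_n^1$.
So each $u_n^1$ is an eigenvector of $T$.
Since
\[\langle Q_3u_n^1,u_{n+1}^1\rangle=t_n\cos\varepsilon_n\sin\varepsilon_n\,\langle b_{n+1},u_{n+1}^1\rangle\ne0,\]
they all lie in one eigenspace, and this eigenspace is stable under the $Q_i$.
It contains $u_n^2=t_n^{-1}Q_2u_n^1$, and hence $b_n$.
The vector $Q_3u_n^1$ is the sum of $(t_n\cos\varepsilon_n)v_n$ and, if $n\geq2$, a multiple of $v_{n-1}$.
By induction the eigenspace contains every $v_n$, and therefore every $u_n^3$.
As $t_n<1$, the vectors $u_n^1,u_n^2,u_n^3$ span the $n$-th summand.
So $T$ is scalar.
\end{proof}

We choose the angles one at a time.
Let $F_0$ be the value of $F(x_1,x_1)$ for $\mathbf Q(t_1)$, which is finite.
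At stage $k$, the angles $\varepsilon_1,\dots,\varepsilon_{k-1}>0$ have been chosen and the others are set to $0$.
Then the sum $\cM_k$ of the first $k$ summands is invariant.
We require that
\begin{enumerate}
\item[(a)] the triple restricted to $\cM_k$ is summable;
\item[(b)] $F(x_1,x_1)<F_0+1$;
\item[(c)] inequality \eqref{eq-large} holds for all $n\le k$.
\end{enumerate}
These conditions hold at stage $1$.
Suppose that they hold at stage $k$.
For $\varepsilon_k=0$, the triple on $\cM_{k+1}$ is the direct sum of the triple on $\cM_k$ and $\mathbf Q(t_{k+1})$, so it satisfies (a)--(c) for $k+1$.
The three conditions together are open in $\varepsilon_k$.
Hence they persist for a sufficiently small $\varepsilon_k>0$.

As $k\to\infty$, the triples of stage $k$ converge strongly to the triple given by the whole sequence $(\varepsilon_n)$.
This limit is irreducible by Lemma~\ref{lem-irreducible}.
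It satisfies $F(x_1,x_1)\le F_0+1$ by (b) and Fatou's lemma, and $F(x_n,y_n)\ge n$ for all $n$ by (c).
The irreducible representation given by Lemma~\ref{lem-dilation} thus has a nonzero diagonal coefficient in $L^p(G)$, and another coefficient that is not in $L^p(G)$.
This proves Theorem~\ref{thm-cowling}.

\end{document}
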